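\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}\newcommand{\bB}{\mathbb{B}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\fib}{fib}
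\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Id}{\mathrm{Id}}

\title{Microlocal Category over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we construct a microlocal category with integer coefficients for every closed symplectic manifold $(M,\omega)$, $\dim M=2n>0$. Tamarkin \cite{T15} built such a category over the Novikov ring, by sheaf theory alone, under two restrictions: $\omega$ has integral periods, and the coefficients are rational. We remove both. The algebra whose modules form our category has no curvature. We also prove the existence of supports and Hamiltonian invariance, which are announced without proof in \cite{T15}.

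Choose Darboux balls $\psi_x:B_r\to M$ centered at the points $x\in M$. Each has its Tamarkin category $\cD_x$, and these form a bundle of categories over $M$. The transition maps $\psi_y^{-1}\psi_z$ are quantized by functors $K(y,z):\cD_z\to\cD_y$, which form a kernel $K$ acting on the sections of the bundle. This kernel is an associative algebra up to homotopy, because associativity involves only a few neighbouring balls, all lying in one chart. The higher coherences involve long chains of balls, and the problem is to construct them.

\begin{Theorem}\label{main}
Let $(M,\omega)$ be any closed symplectic manifold and let $r$ be small enough. Then the product on $K$ extends to a unital $A_\infty$-structure without curvature over the Novikov ring with coefficients in periodic complex cobordism.

Consequently, for every commutative ring $\K$, in particular for $\K=\Z$, the modules over this algebra form a $2$-periodic dg-category $\mu(M,\K)$ over the Novikov ring with coefficients in $\K$. It has the following properties.

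(1) There is a conservative family of functors $\rho_x:\mu(M,\K)\to\cD_x$ with fully faithful left adjoints $\iota_x$, and $\rho_y\iota_z\cong K(y,z)$.

(2) Every object $F$ has a closed support $\ms F\subset M$, which is given in the ball $\psi_x$ by the microsupport of $\rho_xF$. It is empty only for $F=0$.

(3) If $\ms F\cap\ms G=\emptyset$, then $\Hom(F,G)=0$.

(4) For every Hamiltonian diffeomorphism $\phi$ there is an autoequivalence $\Phi$ such that $\ms\Phi F=\phi(\ms F)$. It becomes isomorphic to $\Id$ when the Novikov variable $T$ is inverted in the hom complexes.

(5) For some $\delta>0$, the Hochschild cohomology of the reduction modulo $T^\delta$ is almost isomorphic to the $2$-periodic cohomology of $M$ with coefficients in the Novikov ring modulo $T^\delta$. No power of $T$ annihilates the identity functor of $\mu(M,\Z)$.
\end{Theorem}

The $A_\infty$-structure depends on choices, and no uniqueness is asserted. Our balls are parameterized by $M$, whereas \cite{T15} uses a frame bundle; we do not compare the two models. Nor do we treat the statements on Lagrangian objects announced there, or the comparison with the Fukaya category.

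Among other sheaf-theoretic constructions, Nadler--Shende \cite{NS} and, over the Novikov ring, Ike--Kuwagaki \cite{IK} treat Weinstein manifolds. Kuwagaki--Petr--Shende \cite{KPS} describe Fukaya categories by sheaves for certain monotone integral manifolds whose prequantization bundle has a Weinstein filling. For approaches through deformation quantization and Floer theory see \cite{Ts} and \cite{AGV}.

\subsection{Why complex cobordism}
We build the algebra modulo $T^\delta$ and then lift it. The obstruction is a Hochschild cohomology class. Cap product with it is the non-equivariant part of an $S^1$-equivariant operation on Hochschild homology. This operation vanishes on the classes coming from the categories $\cD_x$, since these already exist over the Novikov ring. Every class comes from them after multiplication by Euler classes $[j](u)$ of characters of $S^1$; these account for the multiply covered characteristics on the boundary of a ball.

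Over $\Z$ one has $[j](u)=ju$, and the argument only shows that the obstruction is torsion. In complex cobordism, $[j](u)$ is a non-zero-divisor on $MU^*(M)[[u]]$ for every $M$. So we solve the problem there and change the coefficients afterwards.

\subsection{Sources of the method}
The family of balls, mobility, the averaging lemma, the division into a classical and a quantum step, and the use of cyclic localization against the obstruction all come from \cite{T15}. The lifting argument is of Bogomolov--Tian--Todorov type; see \cite{KKP,Iw} for categories in characteristic zero. Reaching torsion coefficients through complex oriented theories is an idea of Abouzaid--Blumberg \cite{AB} and Abouzaid--McLean--Smith \cite{AMS} in Floer theory; see also \cite{BP}. The cyclic symmetry of the trace of a ball was used by Chiu \cite{Ch}. Li--Zhang \cite{LZ1,LZ2} relate it to the rotation of Reeb orbits over ring spectra; we prove directly the weaker statement that we need. Proposition \ref{classical} is an instance of the principle that separable algebras rectify, proved by Ramzi \cite{Ra} in the symmetric monoidal case.

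\subsection{Structure of the paper}
Sec.~\ref{ground} fixes notation and lists the results we quote. Sec.~\ref{ball} deals with one ball, and Sec.~\ref{geom} constructs $K$. The classical algebra and its Hochschild complexes are treated in Sec.~\ref{class}, and the quantization in Sec.~\ref{quant}. Properties (1)--(5) are proved in Sec.~\ref{build}.

\section{Ground categories and sheaves}\label{ground}

\subsection{Ground rings}
Let $k$ be periodic complex cobordism, the Thom $E_\infty$-ring of $BU\times\Z$. Then $\pi_{\rm odd}k=0$ and $k[2]\cong k$. The map $BU\times \Z\to\mathrm{Pic}(\Z)$ factors through $\Z$, so $\K[\beta^{\pm1}]$, $|\beta|=2$, is an $E_\infty$-algebra over $k$.

Categories are stable, presentable, $k$-linear $\infty$-categories. Functors preserve colimits and are linear over the base in use. This applies to both functors of an adjunction. An \emph{algebra} is a unital $E_1$-algebra, and $\Hom$ is the mapping spectrum.

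Let $\Lambda=k[\R_{\ge0}]$ be the monoid algebra, graded so that $T^c$ has weight $c$. Let $R_e=\Lambda/T^e$ be its truncation to weights $<e$, and put $R_\infty=\Lambda$. These are $E_\infty$-rings. A module is \emph{almost zero} if its homotopy groups are killed by all $T^c$, $c>0$. Such modules are the modules over the idempotent $\Lambda$-algebra $k$, so they are closed under limits and colimits. The word ``almost'' means ``modulo almost zero modules''.

\subsection{The categories $\cT$ and $\cV$}
For a manifold $X$, let $\cT(X)\subset\Sh(X\times\R_t)$ be the left orthogonal to the sheaves microsupported in $\{\tau\le0\}$ \cite{T08}. The category $\cT=\cT(\mathrm{pt})$ is symmetric monoidal under convolution, with unit $\one=k_{[0,\infty)}$, and $\cT(X)=\Sh(X)\otimes\cT$. Linear functors between these categories are given by kernels \cite{KSZ}.

Let $\cV$ be the category of modules over $\bigoplus_{c\in\R}k_{[c,\infty)}$ in $\cT$. It is $\Lambda$-linear: $T^c$ acts by $k_{[0,\infty)}\to k_{[c,\infty)}$. We extend scalars from $\cT$ to $\cV$ without changing notation, and put $\Gamma=\Hom_\cV(\one,-)$. The map $R_e\to\Gamma(\one\otimes R_e)$, $e<\infty$, is an almost isomorphism \cite{Ku,KZ}.

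In $\cV$ the dual of $\one\otimes R_e$ is $k_{[0,e)}$, and $\varinjlim k_{[0,e)}=\one$. Hence in any $\cV$-linear category
\begin{equation}\label{complete}
\Hom(F,G)=\varprojlim_e\Hom(F,G\otimes R_e).
\end{equation}
Thus the Novikov ring $\varprojlim R_e$ acts on the hom complexes, and reduction modulo any $T^\delta$ is conservative.

\subsection{Microsupport}
For $F\in\cT(X)$, let $\ms F\subset T^*X$ be the closure of the image of the part $\tau>0$ of its microsupport under $(x,t,\xi,\tau)\mapsto(x,\xi/\tau)$. For kernels we apply the antipode to the second factor. For an open $U\subset T^*X$, let $\cT[U]$ be the left orthogonal to the objects with $\ms F\cap U=\emptyset$. We use the standard estimates of \cite{KS} and the following facts, all valid over ring spectra \cite{KSZ,Zh,LZ1}.

(S1) The inclusion of $\cT[U]$ has a right adjoint, giving a projector $P_U\to\Id$. One has $P_UF=0$ iff $\ms F\cap U=\emptyset$. In particular $P_U$ does not change the microsupport inside $U$.

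(S2) $P_{U\times V}=P_U\boxtimes P_V$.

(S3) If $\ms F$ is a compact subset of $U$, then $F\in\cT[U]$.

(S4) An object of $\cT(\Sigma\times X)$ is locally constant along $\Sigma$ iff the $T^*\Sigma$-covector vanishes on its microsupport.

Two consequences will be used. First, a kernel on $\R^n$ microsupported on the diagonal has the form $L\otimes\Id$, and $L\mapsto L\otimes\Id$ is fully faithful. Second, let $N$ be a $\Sigma$-family of kernels such that the $T^*\Sigma$-covector vanishes on the part of $\ms N$ lying over $U\times V$. Then $P_UNP_V$ is locally constant along $\Sigma$. To see this, apply (S2) to the product of $U\times V$ with the complement of the zero section of $T^*\Sigma$.

\subsection{Quantization of families of symplectomorphisms}\label{fam}
Let $\phi:\Sigma\times\R^{2n}\to\R^{2n}$ be a family of symplectomorphisms. A \emph{Hamiltonian} of $\phi$ is a $1$-form $h$ on $\Sigma\times\R^{2n}$, vanishing on the fibers over $\Sigma$, with $\phi^*\omega_0=\omega_0+dh$. It is unique up to a closed $1$-form on $\Sigma$. It lifts $\phi$ to the symplectomorphism $(s,\sigma,z)\mapsto(s,\sigma-h(s,z),\phi_sz)$ of $T^*\Sigma\times\R^{2n}$. A \emph{quantization} of $(\phi,h)$ is an $\Sh(\Sigma)$-linear autoequivalence of $\cT(\Sigma\times\R^n)$ which transforms microsupports by this lift, also in the presence of additional variables.

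Locally on $\Sigma$, quantizations exist for families of compactly supported Hamiltonian flows \cite{GKS}. They also exist for affine families, which are composed of the Fourier transform of \cite{T08}, changes of coordinates, and multiplications by $k_{\{t\ge f\}}$. The last operation, with $f$ a function on $\Sigma$, changes $h$ by an arbitrary exact form. We only use compositions of such families.

Two quantizations of $(\phi,h)$ differ by an invertible local system on $\Sigma$, by (S4). So the quantizations form a locally constant sheaf of spaces. In particular, \emph{a quantization over a deformation retract of $\Sigma$ extends uniquely to $\Sigma$}.

If $\Phi$ quantizes the time-one flow of a compactly supported function $h\ge0$, there is a continuation map $\Id\to\Phi$ whose fiber is microsupported in $\supp h\times\supp h$ \cite{GKS,Zh}.

\subsection{Traces}\label{traces}
We use the following results of \cite{HSS}, valid in any symmetric monoidal $(\infty,2)$-category and natural in it.

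--- The trace of an endomorphism of a dualizable object is multiplicative, and functorial for morphisms admitting a right adjoint.

--- On automorphisms, viewed as families over a circle, the trace is invariant under rotation of the circle. In particular $\HH(\bC)=\Tr\Id_\bC$ carries an $S^1$-action.

--- In the stable case, $\HH$ takes localization sequences to cofiber sequences.

\subsection{Euler elements}
The ring $\pi_0k^{hS^1}=\pi_0k[[u]]$ acts on every $k$-linear object with an $S^1$-action. An \emph{Euler element} is a finite product of the series $[j](u)$, $j\ge1$, of the formal group law. The element $[j](u)$ annihilates $k\otimes(S^1/C_j)_+$. Indeed, this object is a module over the cochains on $S^1/C_j$, and $[j](u)=0$ in $k^*(BC_j)$.

\begin{Lemma}\label{euler}
Euler elements act injectively on $k^*(M)[[u]]$.
\end{Lemma}
\begin{proof}
By Landweber's filtration theorem \cite{La}, the complex cobordism of a finite complex has a finite filtration whose quotients are shifts of $MU_*$ or of $MU_*/(p,v_1,\dots,v_{i-1})$. These rings are domains. Over each of them $[\ell](u)\neq0$ for every prime $\ell$: the leading term is $\ell u$ or $v_iu^{p^i}$. A composition of such series is non-zero as well. So $[j](u)$ is injective on each quotient of the induced filtration of $k^*(M)[[u]]$.
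\end{proof}

\section{The trace of a symplectic ball}\label{ball}

For $X\in\cT$, let $X_{<e}$ be the extension by zero of its restriction to $t<e$. Call an $S^1$-object $X$ supported in $t\ge0$ \emph{negligible} if each $X_{<e}$ is annihilated by an Euler element. Among the $S^1$-objects supported in $t\ge0$, the negligible ones form a thick tensor ideal.

\begin{Proposition}\label{cube}
There is a full subcategory $\cT[B_r]\subset\cG\subset\cT[B_{2\sqrt n\,r}]$, whose inclusion in $\cT(\R^n)$ has a right adjoint, such that

(a) its objects are microsupported in $[-r,r]^{2n}$;

(b) $T^{6r^2}$ annihilates its projector, and hence $P_{B_r}$;

(c) $W=\Cone(\HH(\cG)\to\HH(\cT(\R^n)))$ is negligible and supported in $t\ge2r^2$.
\end{Proposition}
\begin{proof}
By rescaling assume $r=1$. In steps 1)--4), $n=1$.

1) \emph{A projector.} The kernel $S=k_{\{t\ge|x-y|\}}$, with its restriction map to $\Id$, is a projector. Let $\cS$ be its image. The microsupport of $S$ lies in $|p|\le1$ and that of $\Cone(S\to\Id)$ in $|p|\ge1$. Also $\Tr S=\Tr\Id=\one[-1]$.

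Let $l:\cS\to\cT\times\cT$ take the stalks at $x=\pm1$. Its right adjoint $g$ sends the two units to $k_{\{t\ge|x\mp1|\}}$. Thus $lg=\Id\oplus c$, where $c$ swaps the factors and tensors with $k_{[2,\infty)}$. Put $I=\fib(S\to gl)$, so that $lI=c[-1]l$ and $Ig=gc[-1]$. In the tower
$$\cdots\to I\circ I^i\to I^i\to\cdots\to I^0=S$$
the cones are $gc^il[-i]$, supported in $t\ge2i$. So the tower stabilizes on each set $t<e$. Let $G$ be its limit.

By the triangle identities, the transition maps become null after composing with $l$ on the left or with $g$ on the right. Hence $lG=0$ and $Gg=0$. On each set $t<e$, the kernel $Q=\Cone(G\to S)$ is a finite extension of the $gc^il[-i]$. All these kernels are supported in $t\ge0$, so $QG=GQ=0$. Therefore $G$ is a projector, and there is a localization sequence $\mathrm{im}\,G\to\cS\to\cR:=\mathrm{im}\,Q$.

The objects of $\mathrm{im}\,G$ vanish at $\pm1$. So $\mathrm{im}\,G$ is a product of three categories, one for each component of $\R\setminus\{\pm1\}$. Let $\cG$ be the middle factor. Its projector $G_0$ is the part of $G$ lying over $|x|<1$.

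2) \emph{Microsupport and torsion.} Property (a) is clear. In the first variable, the microsupport of $Q$ lies in $\{|x|=1\}\cup\{|p|=1\}$. Hence that of $\Cone(G_0\to\Id)$ avoids $(-1,1)^2$.

The map $T^6$ on $S$ factors through $k_{\{t\ge|x-y-3|+3\}}$. So on $G_0=SG_0$ it factors through a kernel supported in $2\le x\le4$, and is therefore null.

3) \emph{The cone of $\HH(\cR)\to\HH(\cT\times\cT)=\one\oplus\one$ is negligible and supported in $t\ge2$.} Since $g$ is conservative, $\cT\times\cT$ is the category of modules over the monad $gl$ on $\cR$. The cone $a$ of its unit $Q\to gl$ is $\Cone(G\to I)[1]$, which is supported in $t\ge2$.

Filter the monad by $Q\to gl=gl=\cdots$. Taking traces over the category of filtered objects of $\cT$, we get an exhaustive equivariant filtration of $\one\oplus\one$ which starts with $\HH(\cR)$. Its $j$-th quotient $X_j$ is the degree $j$ part of $\HH(A')$, where $A'=Q\oplus a$ is the associated graded monad and $\HH(A')$ refers to its modules. By the normalized bar complex, $X_j$ is an extension of two shifts of $\Tr a^j$. So it is supported in $t\ge2j$.

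The grading is a map of algebras $A'\to A'\otimes k[q]$, split by $q\mapsto1$. The degree $j$ part of $\HH(k[q])$ is $k\otimes(S^1/C_j)_+$. So $X_j$ is an equivariant retract of $\HH(A')\otimes(S^1/C_j)_+$, and $[j](u)$ annihilates it. Only finitely many $X_j$ are non-zero on $t<e$, which proves the claim.

4) \emph{Property (c).} For $X$ supported in $t\ge0$, with stalk $X_0$ at $0$, there is a natural map $X\to X_0\otimes\one$. Indeed $\Hom(X,V\otimes\one)=\Hom(X_0,V)$, since $V_{(0,\infty)}$ is microsupported in $\tau\le0$. Call $X$ \emph{good} if the fiber of this map is negligible. Good objects form a thick subcategory containing $\one$, with any $S^1$-action. By 3), $\HH(\cR)$ is good. Hence so are $\Tr G$, its summand $\Tr G_0$, and $W$.

For $0\le t<2$ we have $G=I$. The restriction of $gl$ to the diagonal over $(-1,1)$, at level $t$, is a sum of constant sheaves on $(-1,-1+t/2]$ and $[1-t/2,1)$. These have no compactly supported cohomology. So $(\Tr G_0)_t=\Gamma_c((-1,1),k)$, which maps isomorphically to $\Gamma_c(\R,k)$. Thus $W$ is supported in $t\ge2$. Being good, it is negligible.

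5) \emph{Arbitrary $n$.} Take the projector $G_0^{\boxtimes n}$. Properties (a), (b) are clear, and (c) follows from multiplicativity of the trace. By 2), $P_{B_1}$ annihilates $\Cone(G_0^{\boxtimes n}\to\Id)$, whence $\cT[B_1]\subset\cG$. The other inclusion follows from (a) and (S3).
\end{proof}

\section{Families of balls in $M$}\label{geom}

\subsection{The bundle of categories}
Fix a compatible almost complex structure on $M$, and Darboux charts $\psi_x$, defined on a ball in $T_xM$, smooth in $x$, with $\psi_x(0)=x$ and $d\psi_x(0)=\Id$. Fix a good cover $U_1,\dots,U_m$, with unitary frames of $TM$ and primitives $\alpha_i$ of $\omega$. Write $\alpha_i-\alpha_j=df_{ij}$.

In the frame over $U_i$ we have $\psi^*\omega=\omega_0+dh_i$ for a unique form $h_i$ which vanishes on the fibers and restricts to $\alpha_i$ on the zero section. If $g_{ij}$ is the change of frame, then $h_j(x,z)-h_i(x,g_{ij}z)$ is a Hamiltonian of $g_{ij}$. It is the sum of the homogeneous quadratic Hamiltonian and $-df_{ij}$. We glue the categories $\Sh(U_i)\otimes\cV(\R^n)$ by quantizations of these families, treating the two summands separately.

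\subsubsection{The quadratic part}
For unitary families with quadratic Hamiltonians, consider the quantizations obtained locally by continuation from $\Id$ along paths in $U(n)$. Continuation around a generator of $\pi_1U(n)$ gives a shift by $\pm2$. Indeed the kernels are defined over the sphere spectrum, so it suffices to know this over $\Z$, for which see \cite[Sec.~5--7]{T15}.

As $k[2]\cong k$, these quantizations of a given family form a torsor under the connected space $BGL_1(k)$, whose homotopy groups lie in odd degrees. The obstructions to lifting the cocycle of the tautological bundle on a complex Grassmannian $\mathrm{Gr}$ lie in $H^{j+2}(\mathrm{Gr},\pi_jBGL_1(k))=0$. Choose a lifting and pull it back by a classifying map of $TM$. We get a bundle $\cC^0$ of categories with fiber $\cT(\R^n)$.

\subsubsection{The scalar part}
The assignment $f\mapsto k_{\{t\ge f\}}$ is symmetric monoidal, and over $\cV$ it factors through $C^\infty/\R$. So the cocycle $(f_{ij})$, with the appropriate sign, defines a bundle $\cV^\omega$ with fiber $\cV$. Up to equivalence it depends only on the class in $H^1(M,C^\infty/\R)=H^2(M,\R)$. No integrality is needed.

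Put $\cC=\cC^0\otimes\cV^\omega$. Let $\cD=\cD^r\subset\cC$ be the image of the projector $P=P_{B_r}$, and let $D$ be its category of global sections. Taking traces relative to $M$, we get a map of local systems with $S^1$-action
$$\tau:\cY_r=\HH(\cD^r)\to\cL=\HH(\cC).$$

\begin{Lemma}\label{line}
$\cL\cong\one[-n]$, with the trivial $S^1$-action.
\end{Lemma}
\begin{proof}
Write $[\omega]=\sum t_i\omega_i$ with $t_i>0$ and $\omega_i$ integral. Then $\cC$ is a tensor product of pull-backs of a bundle on $\mathrm{Gr}$, defined over $\cT$, and of bundles on projective spaces. The latter are defined over the categories of modules over $\bigoplus_{j\in\Z}k_{[jt_i,\infty)}$. The endomorphism rings $E$ of the units of these categories are $k$ and $k[[T^{t_i}]]$, which have no odd homotopy.

The trace of each factor is classified, up to a shift, by a map $X\times BS^1\to BGL_1(E)$, where $X$ is $\mathrm{Gr}$ or a projective space. This map is null, since the source has only even cells.
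\end{proof}

\subsection{Approximate sections of $\tau$}
We use the following observation. If $a_1,\dots,a_m$ are composable maps of sheaves and $a_i$ is null over $U_i$, then their composition is null. Indeed, a map which is null on $U$ factors through the restriction of its source to the complement of $U$. A map out of this restriction is determined on any open set $U'$ containing that complement. This treats a cover by two sets, and the rest is induction.

Put
$$\kappa=(2\sqrt n)^m,\qquad\delta=\delta(r)=2r^2/\kappa^4,\qquad b=b(r)=6mr^2 .$$
Then $b$ is an integer multiple of $\delta$. By the observation and Proposition \ref{cube}(b),
\begin{equation}\label{torsion}
T^b\text{ annihilates }\Id_D .
\end{equation}

\begin{Proposition}\label{sections}
There is an equivariant map $s:\cL\to\cY_r\otimes R_\delta$ such that $\tau s$ is the reduction map. For every finite $e\ge\delta$ there is an Euler element $f$ such that $fs$ lifts to an equivariant map $\lambda:\cL\to\cY_r\otimes R_e$.
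\end{Proposition}
\begin{proof}
We may work with $\cC^0$ over $\cT$ and tensor with $\HH(\cV^\omega)$ afterwards. Put $\cQ_r=\Cone(\cY_r\to\cL)$, $r_0=r/\kappa^2$, $r_1=r/\kappa$. Over each $U_i$, the map $\cQ_{r'}\to\cQ_{2\sqrt n\,r'}$ factors through the object $W$ of Proposition \ref{cube}. By the observation, each of the maps
$$\cQ_{r_0}\to\cQ_{r_1}\to\cQ_r$$
is null on $t<\delta$, and is annihilated on $t<e$ by an Euler element $f$.

Using the first map, we lift $\cL_{<\delta}\to\cL$ to $s_1:\cL_{<\delta}\to\cY_{r_1}$, and $f$ times $\cL_{<e}\to\cL$ to $\lambda_1:\cL_{<e}\to\cY_{r_1}$. On $\cL_{<\delta}$ the difference $\lambda_1-fs_1$ factors through $(\cQ_{r_1})_{<\delta}[-1]$. Using the second map, we see that it vanishes in $\cY_r$. Finally $\cL_{<e}=\cL\otimes k_{[0,e)}$, and $k_{[0,e)}$ is dual to $R_e$ in $\cV$.
\end{proof}

\subsection{The local model}
Choose unitary maps $\gamma_{xy}:T_yM\to T_xM$, smooth near the diagonal, with $\gamma_{xx}=\Id$. For $y=\psi_x(v)$ put $g_{x,v}=\psi_x^{-1}\psi_y\gamma_{xy}^{-1}$. As $\bar r\to0$, the maps $\bar r^{-1}g_{x,\bar rv}(\bar rz)$ tend to $z+v$ in $C^\infty_{\rm loc}$.

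Fix a small $\bar r$. Cutting off a generating function of $g_{x,v}-v$, we get symplectomorphisms $\phi_{x,v}$ of $T_xM$, for all $v\in T_xM$, such that:

--- $\phi_{x,0}=\Id$, and $\phi_{x,v}(z)=g_{x,v}(z)$ for $|v|\le100\bar r$, $|z|\le2\bar r$;

--- $\phi_{x,v}(z)-z-v$ is compactly supported and, after rescaling by $\bar r$, $C^2$-small.

This family is \emph{mobile} in the sense of \cite{T15}: the $v$-component of its Hamiltonian is an injective function of $z$. Indeed, its $z$-derivative is uniformly close to a fixed invertible matrix. From now on $r\le\bar r$.

Normalize the Hamiltonian of $\phi$ so that it restricts to zero over the zero section of $TM$ and, at $z=0$, vanishes on the radial vector field. By Sec.~\ref{fam}, $\phi$ has a unique quantization $\Phi_{x,v}:\cC_x\to\cC_x$ with $\Phi_{x,0}=\Id$.

Write $\int$ for the left adjoint of pull-back along a submersion, that is, direct image with compact supports twisted by the relative dualizing complex. Let $\tilde\iota_v:\cD_x\to\cC_x$ be the restriction of $\Phi_{x,v}$, let $\tilde\rho_v$ be its right adjoint, and put $P_v=\tilde\iota_v\tilde\rho_v$. The functor $\int_v\tilde\iota_v:\Sh(T_xM)\otimes\cD_x\to\cC_x$ has a right adjoint. The resulting monad and comonad are
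$$\tilde K(v,w)=\tilde\rho_v\tilde\iota_w,\qquad E=\int_vP_v .$$
All of this is a family over $x\in M$. We call it \emph{the local model}.

\begin{Lemma}[averaging]\label{aver}
The counit $E\to\Id$ has the form $\varepsilon\otimes\Id:\cE\otimes\Id\to\Id$, for a map $\varepsilon:\cE\to\one$ of local systems on $M$. There is an isomorphism $\cY_r\cong\cE\otimes\cL$ taking $\tau$ to $\varepsilon\otimes1$.
\end{Lemma}
\begin{proof}
Fix $x$, and let $O,O'\subset T_xM$ be disjoint bounded open sets. By Proposition \ref{cube}(a), $P_OP_vP_{O'}=0$ for large $v$. At a point of the microsupport of the family $P_v$ lying over $(\phi_vz,\phi_vz')$, the $v$-covector is the difference of the values of the Hamiltonian at $z$ and $z'$. Over $O\times O'$ we have $z\ne z'$, so this covector is non-zero by mobility. The estimate for proper direct images and (S1), (S2) give $P_OEP_{O'}=0$.

So $E$ is microsupported on the diagonal. Its kernel is thus supported on the diagonal of $\R^n\times\R^n$ and constant along it. These two conditions can be checked for each $x$ separately. Hence $E=\cE\otimes\Id$ for a sheaf $\cE$ on $M$.

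Now take traces. Since $P_v$ is conjugate to $P$, the sheaf $\Tr P_v$ is constant in $v$. So $\cE\otimes\cL=\Tr E=\int_v\Tr P_v\cong\cY_r$, compatibly with the maps to $\cL$.
\end{proof}

\subsection{The kernel $K$}\label{kernel}
Let $\cM$ be the monoidal category of endofunctors of $D$. Its objects are kernels $N(y,z)$, acting by $\int_z$, and $\Tr N=\int_y\Tr N(y,y)$.

For $y=\psi_x(v)$ with $d(x,y)<60\bar r$, give the family $\phi_{x,v}\gamma_{xy}$ the Hamiltonian which on $B_{2\bar r}$ equals
\begin{equation}\label{ham}
h_j(y,z)-h_i(x,\psi_x^{-1}\psi_yz).
\end{equation}
These Hamiltonians are compatible with the gluing of $\cC$. Let $\Psi_{xy}:\cC_y\to\cC_x$ be the quantization with $\Psi_{xx}=\Id$. The equivalence $\Phi_{x,v}^{-1}\Psi_{xy}$ quantizes $\gamma_{xy}$, so it identifies $\cD_y$ with $\cD_x$. Under this identification, $\tilde K$ becomes $P\Psi_{xy}^{-1}\Psi_{xz}P$.

\begin{Proposition}\label{K}
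There is a kernel $K\in\cM$, supported in $d(y,z)\le3r$, whose pull-back to the set $d(x,y),d(x,z)<50\bar r$ is $\tilde K$. In particular $K(y,z)=P\Psi_{yz}P$. It is a unital associative algebra in the homotopy category of $\cM$. There is a bimodule isomorphism $K\circ K\cong\cE\otimes K$ in that category, taking the product to $\varepsilon\otimes1$.
\end{Proposition}
\begin{proof}
Over $B_r\times B_r$, the terms of (\ref{ham}) containing $dx$ cancel in the Hamiltonian of $\Psi_{xy}^{-1}\Psi_{xz}$. So $\tilde K$ is locally constant in $x$ for fixed $y,z$. By (S2) it vanishes unless $\psi_y(B_r)$ meets $\psi_z(B_r)$. The projection $p:(x,y,z)\mapsto(y,z)$ is a submersion whose fibers are intersections of two small geodesic balls, hence convex. So $\tilde K$ descends to the image of $p$, and we extend it by zero.

Now restrict to $d(x,y),d(x,z)<30\bar r$. Here $p^*$ is fully faithful on kernels supported in $d(y,z)\le12\bar r$. It commutes with compositions of at most four factors $K$, because the intermediate points stay within $50\bar r$ of $x$. So $p^*K^j=\tilde K^j$ for $j\le4$. Morphisms between these objects, possibly tensored with local systems, descend uniquely and compatibly with composition. Apply this to the unit and product of $\tilde K$, to the isomorphism $\tilde K^2=\tilde\rho E\tilde\iota\cong\cE\otimes\tilde K$, and to the identities which they satisfy.
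\end{proof}

We call this product and unit \emph{standard}.

\section{The classical level}\label{class}

\subsection{The algebra modulo $T^\delta$}
Put $K_\delta=K\otimes R_\delta$. By Proposition \ref{sections} and Lemma \ref{aver}, $\varepsilon$ has a section $s$ modulo $T^\delta$. So the product of $K_\delta$ has a bimodule section in the homotopy category; that is, $K_\delta$ is \emph{separable}. Such a section gives the usual contraction, in positive degrees, of the Hochschild chain and cochain complexes formed from the homotopy groups of $\Tr K_\delta^{\bullet+1}$ and $\Hom(K_\delta^\bullet,K_\delta)$.

\begin{Proposition}\label{classical}
The standard product and unit extend to an $R_\delta$-linear algebra structure on $K_\delta$.
\end{Proposition}
\begin{proof}
We use Robinson's obstruction theory \cite{Ro}, which involves only the endomorphism operad. Given a non-unital $A_{j-1}$-structure, $j\ge4$, the obstruction to extending it over the $j$-th associahedron lies in $\pi_{j-3}\Hom(K_\delta^j,K_\delta)$. The boundary of the next associahedron shows that it is a Hochschild cocycle. Altering the $(j-1)$-ary operation changes it by an arbitrary coboundary. By separability it can be made zero.

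Each operation is altered only once, so we obtain a non-unital $A_\infty$-structure. It has a homotopy unit, hence is unital by \cite[Sec.~5.4.3]{HA}.
\end{proof}

\subsection{Admissible algebras}
Let $\delta\le e\le\infty$. Call an $R_e$-linear algebra structure $A$ on $K\otimes R_e$ \emph{admissible} if its product and unit are standard modulo $T^\delta$. Let $\bC$ be the category of $A$-modules in $D\otimes R_e$. It is dualizable, because $D$ is.

Let $\rho:\Sh(M)\otimes\bC\to D\otimes R_e$ be the $\Sh(M)$-linear extension of the forgetful functor. By self-duality of $\Sh(M)$, there is a unique $\Sh(M)$-linear functor $\iota$ in the opposite direction such that $\int_M\iota$ is the free module functor. On stalks, $\rho_y\iota_z=K(y,z)\otimes R_e$.

\begin{Lemma}\label{adj}
The functor $\iota$ is fully faithful and is left adjoint to $\rho$, over $\Sh(M)$.
\end{Lemma}
\begin{proof}
We have $\rho\iota\cong\Id$, since $K(y,y)=\Id$. The counit $\int_M\iota\rho\to\Id_\bC$ gives, by adjunction, a map $\epsilon:\iota\rho\to\Id$. It suffices to show that $\rho\epsilon$ and $\epsilon\iota$ are invertible. We test the first on free modules, the second after the forgetful functor, and both modulo $T^\delta$. They become the restrictions to $w=y$ and to $w=z$ of the map $K(y,w)K(w,z)\to K(y,z)$ adjoint to the standard product. In the local model this is $\tilde\rho_yP_w\tilde\iota_z\to\tilde\rho_y\tilde\iota_z$, which is invertible in both cases.
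\end{proof}

\subsection{Hochschild complexes}
Let $H=\HH(\bC)$, taken over $\cV\otimes R_e$, and put $H_c=H\otimes_{R_e}R_c$. For an $R_e$-module $J$, put $\HH^\bullet(J)=\Hom(\Id_\bC,\Id_\bC\otimes J)$. Taking the trace of a natural transformation gives a cap product $\HH^\bullet(J)\otimes\Gamma H\to\Gamma(H\otimes J)$.

By Lemma \ref{adj}, $\iota$ induces an equivariant map from $\cY_r\otimes R_e$ to the constant sheaf with stalk $H$. Equivalently, it induces
\begin{equation}\label{YH}
Y\otimes R_e\to H,\qquad Y=\int_M\cY_r .
\end{equation}
Put $Z=\int_M\cL$. By Lemma \ref{line} and the complex orientation of $M$, the object $Z$ is $\Gamma(M,\one)[n]$ with the trivial action. Let $\sigma_0\in\pi_n\Gamma Z$ correspond to $1$.

\begin{Proposition}\label{hoch}
(a) The composition of $s$ and (\ref{YH}) is an equivariant isomorphism $Z\otimes R_\delta\to H_\delta$.

(b) Cap product with $\sigma_0$ is an isomorphism $\HH^\bullet(R_\delta)[n]\to\Gamma H_\delta$.
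\end{Proposition}
\begin{proof}
Everything in this proof is reduced modulo $T^\delta$. The bar resolution presents $H$ as the realization of $\Tr K^{\bullet+1}$, with augmentation (\ref{YH}), and $\HH^\bullet$ as the totalization of $\Hom(K^\bullet,K)$. By separability both spectral sequences are concentrated in simplicial degree $0$. For $H$ we apply this to the stalks in $t$.

(a) We compute the two faces $\Tr K^2\to\Tr K=Y$. The source is the integral over $M\times M$ of $\Tr(K(y,z)K(z,y))$, which in the local model is $\Tr(P_vP_w)$. The faces are the integrals of the maps to $\Tr P_v$ and $\Tr P_w$ given by the counits. Both targets are the local system $\cY_r$, extended to a neighbourhood of the diagonal.

Integrate first over $z$, using the model centered at $x=y$. We get the two maps
$$\Tr(PE)\to\Tr P,\qquad\Tr(PE)\to\Tr E\cong\cY_r .$$
By Lemma \ref{aver} they are $1\otimes\varepsilon$ and $\varepsilon\otimes1$, from $\cE\otimes\cE\otimes\cL$ to $\cE\otimes\cL$. Together with $\varepsilon:\cE\otimes\cL\to\cL$ they form a coequalizer diagram split by $s$. It stays split after integrating over $M$ and taking homotopy groups of stalks. This proves (a).

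(b) By Lemma \ref{adj}, $\Hom(\Id_D,K)=\End(\iota)$ is the spectrum of $\Sh(M)$-linear endomorphisms $a$ of $\Id_D$. Thus $\pi_*\HH^\bullet$ consists of those $a$ for which $aK=Ka$ as endomorphisms of $K$. Every scalar $c\in\pi_*\End(\one_M)$ has this property, because $K$ is supported near the diagonal.

Conversely, let $aK=Ka$. The endomorphisms of $\Id_\cD$ form a locally constant sheaf. So in the local model $a$ extends from small $v$ to all $v$. It then acts on $E=\int\tilde\iota_v\tilde\rho_v$, necessarily as $a_\cE\otimes\Id$. Hence $KaK=a_\cE\otimes1$ on $K^2=\cE\otimes K$. On the other hand $KaK=aKK=1\otimes aK$. Composing with $s$ and $\varepsilon$, we see that $aK$ is multiplication by the scalar $\varepsilon a_\cE s$. Restricting to the diagonal, we see that $a$ is this scalar.

So $\pi_*\HH^\bullet$ consists of the scalars. A scalar acts on $Y$, and hence on $Z\cong H$, by multiplication. This proves (b).
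\end{proof}

\section{Quantization}\label{quant}

Let $e<e'\le2e$ be multiples of $\delta$, and let $A$ be admissible over $R=R_e$. Let $f,\lambda$ be as in Proposition \ref{sections}, for $e'$.

\subsection{Equivariant classes come from the balls}
Put $N_c=\pi_*(\Gamma H_c)^{hS^1}$ for $c\le e$, and $F=\Lambda^*(M\times BS^1)$. The natural map from $F$ to $\pi_*(\Gamma Z)^{hS^1}$, followed by $\lambda$ and (\ref{YH}), gives compatible maps $\lambda_c:F\to N_c$. We suppress shifts of degree.

\begin{Lemma}\label{N}
Let $c=j\delta\le e$. The following hold modulo almost zero modules: $f$ is injective on $N_c$; $f^jN_c\subset\lambda_c(F)$; and $N_c\to\pi_*\Gamma H_\delta$ is onto.
\end{Lemma}
\begin{proof}
We work modulo almost zero modules. By Proposition \ref{hoch}(a),
$$N_\delta=R_\delta^*(M\times BS^1)=\Big(\bigoplus_{0\le a<\delta}k^*(M)\,T^a\Big)[[u]],$$
and $\lambda_\delta$ is $f$ times the obvious surjection. The module $N_\delta$ embeds in a product of copies of $k^*(M)[[u]]$. So the case $j=1$ follows from Lemma \ref{euler}.

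Consider the sequence $R_\delta\xrightarrow{T^c}R_{c+\delta}\to R_c$. Its connecting map $N_c\to N_\delta$ vanishes on $\lambda_c(F)$, hence on $f^jN_c$. Since $f$ is injective on $N_\delta$, it is zero. Thus
$$0\to N_\delta\to N_{c+\delta}\to N_c\to0$$
is exact. All three statements for $c+\delta$ follow; for the second, note that the first arrow takes $\lambda_\delta(z)$ to $\lambda_{c+\delta}(T^cz)$.
\end{proof}

\subsection{The obstruction}
Let $J=\fib(R_{e'}\to R)\cong R_{e'-e}$. For a finite complex $X$, form the tensor $X\otimes R$ in graded $E_\infty$-algebras over $\Lambda$, and let $\bB(X)$ be its truncation to weights $<e'$. We have $R=\Cone(T^e:\Lambda\to\Lambda)$, and in a tensor power of this cone the terms containing two upper cells have weight $\ge2e$. So, as a module,
$$\bB(X)=\Cone(J\otimes X_+\to R_{e'})$$
for finite sets $X$, and then, by geometric realization, for all $X$. Writing $\bB=\bB(S^1)$, we get pull-back presentations
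\begin{equation}\label{pull}
R_{e'}=R\times_{\bB(S^0)}R,\qquad\bB(S^0)=R\times_{\bB}R .
\end{equation}

The circle acts on $\bB$, and the maps $R_{e'}\to\bB\to R$ are equivariant. The fiber of the second map is $J\otimes S^{\mathbb C}$. By the complex orientation this is $J[2]$ with the trivial action. It lies in weights $[e,2e)$, so all spaces of graded maps from its higher tensor powers to itself are contractible. Hence $\bB$, as an associative $R$-algebra, is the trivial square-zero extension $R\oplus J[2]$. For the same reason, $\bB$ acts on $J[2]$ through $R$, equivariantly.

Let $\Alg(S)$ be the space of $S$-linear algebra structures on $K\otimes S$. It depends only on the operad $\Hom(K^\bullet,K\otimes S)$, so it takes (\ref{pull}) to pull-backs. The points of $S^1$ give a circle of maps $R\to\bB$. Along it, $A$ traces a loop $\theta$ in the fiber of $\Alg(\bB)\to\Alg(R)$ over $A$. By (\ref{pull}), \emph{$A$ lifts to $R_{e'}$ if $\theta$ is contractible}.

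The loop $\theta$ is an automorphism of the algebra $A\otimes_R\bB$, trivialized modulo $J[2]$ and on the underlying kernel. Automorphisms trivialized modulo $J[2]$ are derivations, that is, bimodule maps $\fib(A\circ A\to A)\to A\otimes J[2]$ \cite[Sec.~7.3.5]{HA}. Let $\Der$ be their spectrum. Then $\theta\in\pi_0\Theta$, where we have fiber sequences of $\Lambda$-modules
\begin{equation}\label{seq}
\begin{gathered}
\Theta\to\Der\to\Hom(K,K\otimes J[2]),\\
\Hom(\Id_D,K\otimes J[2])\to\Der\to\HH^\bullet(J)[3].
\end{gathered}
\end{equation}
Let $o\in\pi_{-3}\HH^\bullet(J)$ be the image of $\theta$. By construction it is the class of the extension of bimodules
\begin{equation}\label{ext}
A\otimes J[2]\to(A\otimes_R\bB)_\theta\to A,
\end{equation}
where one of the two actions on the middle term is twisted by $\theta$.

\subsection{Vanishing}
\begin{Proposition}\label{vanish}
The class $o$ is annihilated by $T^\eta$ for every $\eta>0$.
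\end{Proposition}
\begin{proof}
1) Extend the scalars of $\bC$ along the circle of maps $R\to\bB$, and take the trace of the monodromy. By Sec.~\ref{traces} this is an $S^1$-equivariant $\bB$-module $\mathrm{ch}(\bC)$, the categorified Chern character of \cite{HSS}. Its reduction to $R$ is $H$. So we have an equivariant fiber sequence
$$H\otimes J[2]\to\mathrm{ch}(\bC)\to H$$
with a connecting map $\partial:N_e\to N_{e'-e}$. The monodromy is given by the middle bimodule of (\ref{ext}). Hence, forgetting the circle, this sequence is the trace of (\ref{ext}), and its connecting map is cap product with $o$.

2) Apply the same construction, relative to $M$, to the functor $\iota$ of Lemma \ref{adj}. Its source is extended from $\Lambda$. The corresponding family over the circle is therefore equivariantly constant, and its trace is $\cY_r\otimes\bB$. So (\ref{YH}) lifts to an equivariant map
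$$Y\otimes R_{e'}\to Y\otimes\bB\to\mathrm{ch}(\bC).$$
The map $\lambda$ is defined modulo $T^{e'}$. Hence $\partial$ vanishes on $\lambda_e(F)$. By Lemma \ref{N}, applied to the source and to the target, $\partial$ is almost zero.

3) Fix $\eta>0$. By Lemma \ref{N} there is a class in $N_e$ whose image $\sigma\in\pi_n\Gamma H$ reduces to $T^\eta\sigma_0$. By 1) and 2), $T^\eta o\cap\sigma=0$.

The map $\cap\,\sigma:\HH^\bullet(J')[n]\to\Gamma(H\otimes J')$ is exact in $J'$. For $J'=R_\delta$ it is $T^\eta$ times an isomorphism, by Proposition \ref{hoch}(b), so the homotopy groups of its fiber are killed by $T^{2\eta}$. For $J'=J\cong R_{j\delta}$ they are therefore killed by $T^{2j\eta}$. Thus $T^{(2j+1)\eta}o=0$, and $\eta$ is arbitrary.
\end{proof}

\begin{Corollary}\label{step}
Let $e\ge7b$ be a multiple of $\delta$, and let $A$ be admissible over $R_e$. Then the reduction of $A$ modulo $T^{e-3b}$ lifts to $R_{e+b}$.
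\end{Corollary}
\begin{proof}
Take $e'=e+4b$. By (\ref{torsion}), $T^b$ annihilates both $\Hom$ terms of (\ref{seq}), and $T^bo=0$. Hence $T^{3b}\theta=0$.

The pair $(e-3b,e+b)$ also satisfies $e+b\le2(e-3b)$. It has the same module $J\cong R_{4b}$, and the same spectrum $\Theta$, since $\Theta$ depends only on $A$ modulo $T^{4b}$. Reduction maps the rings $\bB(X)$ of the first pair to those of the second. On $J$ it is multiplication by $T^{3b}$, and by weights this determines the map of square-zero extensions. So the obstruction for the second pair is $T^{3b}\theta=0$.
\end{proof}

\subsection{Iteration}
Choose $r$ so small that $7b(r)\le\delta(\bar r)$. Proposition \ref{classical}, for the radius $\bar r$, gives a monad modulo $T^{\delta(\bar r)}$. Compose its free module adjunction with the adjunction given by $\cD^r\subset\cD^{\bar r}$. The resulting monad has as its kernel the kernel $K$ of radius $r$. Its product and unit are standard, because the same operation relates the two local models. We thus have an admissible algebra $A_{7b}$ over $R_{7b}$.

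Corollary \ref{step} now gives admissible algebras $A_{jb}$, $j\ge7$, with identifications of $A_{(j+1)b}$ and $A_{jb}$ modulo $T^{(j-3)b}$. Their reductions define a point of $\varprojlim\Alg(R_e)$. By (\ref{complete}) this limit is $\Alg(\Lambda)$. We have obtained an algebra structure $A$ on $K$.

Its product and unit are standard modulo $T^{4b}$. By (\ref{torsion}), reduction modulo $T^{4b}$ is injective on $\pi_0\Hom(K^j,K)$. So they are standard over $\Lambda$. This proves the first assertion of Theorem \ref{main}.

\section{The microlocal category and its properties}\label{build}

Extend the scalars from $k$ to $\K[\beta^{\pm1}]$, and let $\mu=\mu(M,\K)$ be the category of $A$-modules in $D$. Property (1) is Lemma \ref{adj}.

\subsection{Supports}
Let $O\subset\psi_y(B_r)\cap\psi_z(B_r)$ be open, and let $\cD_z[O]\subset\cD_z$ be the image of the projector of $\psi_z^{-1}O$. For $G\in\cD_z[O]$, the object $\rho_y\iota_zG$ lies in $\cD_y[O]$. The counit $\iota_y\rho_y\iota_zG\to\iota_zG$ is invertible. Indeed, after applying $\rho_w$ both sides vanish if $w$ is far from $z$. Otherwise the map becomes $\tilde\rho_wP_y\tilde\iota_zG\to\tilde\rho_w\tilde\iota_zG$ in the local model, where $\tilde\iota_zG$ lies in the image of $P_y$.

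So $\iota_y\cD_y[O]=\iota_z\cD_z[O]$. An object $F$ is right orthogonal to this subcategory iff $\ms\rho_zF$ avoids $\psi_z^{-1}O$, and likewise for $y$. Hence the sets $\psi_x(\ms\rho_xF\cap B_r)$ agree on overlaps and define a closed set $\ms F\subset M$. If it is empty, then all $\rho_xF$ vanish by (S1). This proves (2).

The formula for $K$ also shows that $\ms\iota_xG=\psi_x(\ms G)$ whenever $\ms G$ is a compact subset of $B_r$.

\subsection{Separation}
Let $r'<r$. By (2), the functor which sends $F\in\mu$ to the section $F':x\mapsto P_{B_{r'}}\rho_xF$ of $\cD^{r'}$ is conservative. It preserves colimits and has a left adjoint, so it is monadic. The kernel of its monad is the kernel $K'$ of radius $r'$. Thus $\Hom(F,G)$ is the totalization of $\Hom(K'^{\,\bullet}F',G')$.

By Proposition \ref{K}, $K'^{\,j}$ is the tensor product of $K'$ with a local system for every $j\ge1$. So all the sheaves $K'^{\,j}F'$ are supported within distance $5r'$ of $\ms F$, while $G'$ is supported within $2r'$ of $\ms G$. For small $r'$ these supports are disjoint. This proves (3).

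\subsection{Hamiltonian invariance}
By the fragmentation lemma \cite{Ba}, $\phi$ is a product of time-one maps of functions compactly supported in balls $\psi_x(B_r)$. Adding a large bump function which is constant on the support, we write each factor as a quotient of two time-one maps of non-negative functions. So assume that $\phi$ is generated by $h\ge0$, supported in $\psi_x(B_r)$.

Let $\Phi_0$ be its quantization in $\cC_x$, and put $N=\fib(\Id\to\Phi_0)$. By (S3), $N=PNP$. Define
$$\Phi=\Cone(\iota_xN\rho_x\to\iota_x\rho_x\to\Id_\mu).$$
Then $\Phi\iota_x=\iota_x\Phi_0$ and $\rho_x\Phi=\Phi_0\rho_x$, and the map $\Id\to\Phi$ is invertible on $\ker\rho_x$. Every object is an extension of an object $F\in\ker\rho_x$ by an object $\iota_xG$, and $\Hom(\iota_xG,F)=0$. So $\Phi$ is an equivalence provided that it is invertible on $\Hom(F,\iota_xG)$. The fiber of this map is $\Hom(F,\iota_xNG)$, which vanishes by (3).

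The equality $\ms\Phi F=\phi(\ms F)$ holds in the ball because $\rho_x\Phi=\Phi_0\rho_x$. It holds outside $\supp h$ because the fiber of $F\to\Phi F$ is supported in $\supp h$. By (\ref{torsion}), $T^b$ annihilates the fiber of $\Id\to\Phi$. This proves (4).

\subsection{The identity functor is not torsion}
The proof of Proposition \ref{hoch} applies after any extension of scalars, which gives the first part of (5).

Over $\Q[\beta^{\pm1}]$ Euler elements are unit multiples of powers of $u$, so Lemma \ref{N} applies as well. It shows that $\pi_*\Gamma H_c\to\pi_*\Gamma H_\delta$ is almost onto for every multiple $c$ of $\delta$. By the sequence $R_{c-\delta}\xrightarrow{T^\delta}R_c\to R_\delta$, the map $T^\delta:\pi_*\Gamma H_{c-\delta}\to\pi_*\Gamma H_c$ is almost injective. So the image of $T^{c-\delta}$ on $\pi_*\Gamma H_c$ is almost isomorphic to $\pi_*\Gamma H_\delta$, which is not almost zero.

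A power of $T$ annihilating the identity functor of $\mu(M,\Z)$ would annihilate that of $\mu(M,\Q)$, and hence all the $H_c$. This completes the proof of Theorem \ref{main}.

\end{document}
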